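\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Prune}{\textnormal{\textsc{Prune}}}
\newcommand{\Localize}{\textnormal{\textsc{Localize}}}
\newcommand{\Split}{\textnormal{\textsc{Split}}}
\newcommand{\Recurse}{\textnormal{\textsc{Recurse}}}

\title{Reachability Diameter: Beyond Matrix Multiplication,\\ with Matching Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reachability diameter of a digraph is its largest finite distance. In unweighted digraphs it can be computed exactly in matrix multiplication time $\Ot(n^\omega)$. The polynomially faster algorithms known for dense graphs all lose a polynomial factor, and Bals et al.\ asked what approximation is possible in this range.

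For every fixed $\eps>0$ we give a randomized $(\log\log n)^{O(1/\eps)}$-approximation that runs in time $O(n^{2+\eps})$ and uses only sampling and breadth-first search. A $(\log n)^{o(1)}$-approximation takes time $n^{2+o(1)}$, which is almost linear on dense graphs. The algorithm builds a shortcut set of hopbound $(\log\log n)^{O(1/\eps)}$ in time $O(T^{1+\eps})$, where $T$ is the size of the transitive closure. This is optimal up to the factor $T^{\eps}$, and improves the time $\Ot(T^{\omega/2})$ that Kogan and Parter need for hopbound $O(\log n)$.

We also show that every $n^{o(1)}$-approximation needs time $n^{2-o(1)}$, even on sparse DAGs, unless satisfiability of branching programs can be decided exponentially faster than by exhaustive search. Under this hypothesis, the time exponent of subpolynomial approximation is exactly $2$.
\end{abstract}

\section{Introduction}

The reachability diameter $D$ of a digraph is the largest distance from a vertex to another vertex that it can reach. Unlike the classical diameter, it is informative for graphs that are not strongly connected. It is also the quantity that a \emph{shortcut set} is designed to reduce. A shortcut set with \emph{hopbound} $h$ is a set of edges of the transitive closure whose addition brings the reachability diameter down to at most $h$.

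Graphs in this paper are unweighted unless stated otherwise. We write $n$ and $m$ for the numbers of vertices and edges, and $T\le n^2$ for the number of reachable pairs. An estimate $\widehat D$ is a $\rho$-approximation if $D/\rho\le\widehat D\le D$. Bals, Blikstad, Dadush, Nazari, and Schmidt~\cite{bals} began the study of computing $D$ and gave an $n^{1/2+o(1)}$-approximation in near-linear time. Tierno and Yang~\cite{ty} improved the factor to $n^{1/3+o(1)}$.

\paragraph{The matrix multiplication barrier.}
Repeated squaring finds $D$ exactly in time $\Ot(n^\omega)$, where currently $\omega\le 9/4$~\cite{omega,pass}. Bals et al.\ gave evidence that this cost is hard to avoid. Under hypotheses on Boolean matrix multiplication, a factor below $2$ requires time $n^{\omega-o(1)}$, and time $n^{3-o(1)}$ for combinatorial algorithms. For weighted graphs, the simplicial vertex hypothesis rules out every polynomial factor in time $n^{\omega-\Omega(1)}$. For unweighted graphs, the range between the factor $2$ and polynomial factors remained open. The following question is part of their first open problem, and Tierno and Yang's algorithm addresses its polynomial end.

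\begin{problem}[\cite{bals}]\label{pbl:mm}
How well can the reachability diameter of an unweighted digraph be approximated in less than matrix multiplication time?
\end{problem}

We show that an almost constant factor is attainable in almost quadratic time.

\begin{theorem}\label{thm:diam}
For every fixed $\eps\in(0,1)$, a randomized algorithm computes, with high probability, a $(\log\log n)^{O(1/\eps)}$-approximation to the reachability diameter in time $O(T^{1+\eps})\le O(n^{2+2\eps})$. A $(\log n)^{o(1)}$-approximation can be computed in time $T^{1+o(1)}\le n^{2+o(1)}$.
\end{theorem}

The algorithm is combinatorial: it only samples vertices and runs BFS. We do not obtain a constant factor, and whether one is possible in time $O(n^{2+\eps})$ remains open.

\paragraph{History of dense shortcut construction.}
Shortcut sets go back to Thorup~\cite{thorup}. Hesse~\cite{hesse} showed that subpolynomial hopbound can require $n^{2-o(1)}$ edges, even in sparse graphs. The near-linear time constructions of Fineman~\cite{fineman} and of Jambulapati, Liu, and Sidford~\cite{jls} reach hopbounds $\Ot(n^{2/3})$ and $n^{1/2+o(1)}$.

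Two recent papers study what more time, or more edges, can buy. Ashvinkumar, Bernstein, Probst Gutenberg, and Saranurak~\cite{abgs} obtain hopbound $(n^{\omega+o(1)}/m)^{1/(2\omega-2)}$ in near-linear time. On dense graphs this is polynomial unless $\omega=2$, and it is $n^{1/4+o(1)}$ without fast matrix multiplication. Kogan and Parter~\cite{kp} obtain hopbound $O(\log n)$ in time $\Ot(T^{\omega/2})$, and constant hopbounds at a slightly larger exponent. Both papers reduce the task to transitive closures of smaller graphs, which is where $\omega$ enters. We remove this dependence.

\begin{theorem}\label{thm:shortcut}
For every integer $r$ with $4\le r\le\log\log n$, a randomized algorithm computes, with high probability, a shortcut set of hopbound $(\log\log n)^{O(r)}$ in time $T^{1+O(1/r)}$. Each shortcut edge $(u,v)$ is output together with the exact distance from $u$ to $v$ in the input graph.
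\end{theorem}

The running time is unconditionally optimal up to the factor $T^{O(1/r)}$, because there are graphs in which every shortcut set of hopbound $O(\log n)$ has $T^{1-o(1)}$ edges~\cite{hesse,kp}. Theorem~\ref{thm:diam} follows by reporting the largest of the computed distances. Combining Theorem~\ref{thm:shortcut} with the partition of~\cite{jls} gives, in almost-linear time, the hopbound that Ashvinkumar et al.\ obtain only if $\omega=2$.

\begin{corollary}\label{cor:density}
If $m\ge n$, then a shortcut set of hopbound $n^{1+o(1)}/\sqrt m$ and an $(n^{1+o(1)}/\sqrt m)$-approximation to the reachability diameter can be computed in time $m^{1+o(1)}$, with high probability.
\end{corollary}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Task} & \textbf{Factor or hopbound} & \textbf{Time} & \textbf{Source}\\
\hline
Diameter & $1$ & $\Ot(n^\omega)$ & \cite{bals}\\
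 & $n^{1/3+o(1)}$ & $\Ot(m+n)$ & \cite{ty}\\
\hline
Shortcuts & $O(\log n)$ & $\Ot(T^{\omega/2})$ & \cite{kp}\\
 & $(n^{\omega+o(1)}/m)^{1/(2\omega-2)}$ & $\Ot(m)$ & \cite{abgs}\\
\hline
Both & $(\log\log n)^{O(1/\eps)}$ & $O(T^{1+\eps})$ & Theorems~\ref{thm:diam}, \ref{thm:shortcut}\\
 & $n^{1+o(1)}/\sqrt m$ & $m^{1+o(1)}$ & Corollary~\ref{cor:density}\\
\hline
Diameter & $n^{o(1)}$ & needs $n^{2-o(1)}$ & Theorem~\ref{thm:lb} (conditional)\\
\hline
\end{tabular}
\caption{Reachability diameter and shortcut sets in unweighted digraphs.}
\end{table}

\paragraph{Polynomial approximation loss.}
Tierno and Yang also considered the following question.

\begin{problem}[\cite{ty}]\label{pbl:linear}
Can the reachability diameter be approximated within a subpolynomial factor in near-linear time?
\end{problem}

They answered it negatively under the $3$-uniform Hyperclique hypothesis, by ruling out the factor $n^{2/15-\eps}$. That hypothesis has since been refuted~\cite{fischer,cimy}. We adapt their construction so that it starts from satisfiability of branching programs (Hypothesis~\ref{hyp:bp} below). This recovers their exponent, and shows that the running time in Theorem~\ref{thm:diam} is essentially optimal as a function of $n$.

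\begin{theorem}\label{thm:lb}
Assume Hypothesis~\ref{hyp:bp}. The following hold for randomized algorithms with success probability $2/3$.
\begin{enumerate}
\item[(i)] For every $\eps\in(0,1/2)$ there is $\delta>0$ such that no algorithm computes an $n^\delta$-approximation in time $O(n^{2-\eps})$, even on DAGs with at most $n^{1+\eps}$ edges.
\item[(ii)] For every $\eps\in(0,2/15)$, no algorithm computes an $n^{2/15-\eps}$-approximation in time $(m+n)^{1+o(1)}$, even on DAGs.
\end{enumerate}
\end{theorem}

Up to $n^{o(1)}$ factors in the running time, the answer to Problem~\ref{pbl:linear} therefore depends on the density. It is yes when $m=n^{2-o(1)}$. It is conditionally no when $m=n^c$ for a constant $1<c<2$, since the hard instances can be padded with a bipartite graph. We do not determine the best polynomial factor for sparse graphs.

\subsection{AI Disclosure}
The results and the text of this paper were produced by an AI model. The proofs have not been checked by a human referee or a proof assistant.

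\section{Technical Overview}

\subsection{Preliminaries}

Let $G=(V,E)$ be a simple digraph, possibly with cycles. Logarithms are binary, and $[y]=\{0,\dots,y-1\}$. ``With high probability'' means with probability at least $1-n^{-c}$ for any desired constant $c$. We write $u\leadsto v$ if $u$ reaches $v$, including the case $u=v$.

A set $H\subseteq V$ is \emph{convex} if $u\leadsto v\leadsto w$ and $u,w\in H$ imply $v\in H$. Every path between two vertices of a convex set stays inside it. Hence distances in $G[H]$ equal distances in $G$, a fact that is also central in~\cite{bals,ty}. For $v\in H$, let $R_H^-(v)$ and $R_H^+(v)$ be the sets of \emph{ancestors} and \emph{descendants} of $v$ in $H$; both contain $v$. Put
\[
T(H)=\sum_{v\in H}|R_H^-(v)|=\sum_{v\in H}|R_H^+(v)|.
\]
Then $T=T(V)$ and $|H|+|E(G[H])|\le T(H)\le|H|^2$.

A subset of $H$ is an \emph{up-set} if it is closed under taking descendants in $H$, and a \emph{down-set} if it is closed under taking ancestors in $H$. Up-sets and down-sets of convex sets are convex, and so are intersections of convex sets. An algorithm is always given a convex set $H$ together with the adjacency lists of $G[H]$.

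A \emph{chain} of length $k$ is a sequence $v_0\leadsto v_1\leadsto\dots\leadsto v_k$, with repetitions allowed. To \emph{search} from $s$ in a convex set $H\ni s$ is to run forward and backward BFS from $s$ in $G[H]$. The search contributes the shortcut edges $(u,s)$ for $u\in R_H^-(s)$ and $(s,v)$ for $v\in R_H^+(s)$, along with their exact lengths. It \emph{bridges} a chain if there are $i<j$ with $v_i,v_j\in H$ and $v_i\leadsto s\leadsto v_j$.

\subsection{Lower Bound}

A \emph{branching program} is a DAG with a start node and two sinks, labelled $0$ and $1$. Every other node queries one Boolean variable and has one outgoing edge for each answer. An assignment is satisfying if it leads from the start node to the $1$-sink.

\begin{hypothesis}\label{hyp:bp}
For every $\eta>0$, no randomized algorithm with error at most $1/3$ decides, in time $2^{(1-\eta)N}S^{O(1)}$, whether a branching program with $N$ variables and $S$ nodes is satisfiable.
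\end{hypothesis}

Hypotheses of this kind were introduced by Abboud, Hansen, Vassilevska Williams, and Williams~\cite{ahvw}. A De Morgan formula has a branching program of linear size, so Hypothesis~\ref{hyp:bp} follows from the same statement for formulas, or for CNFs of unbounded width. The recently reported refutations of ETH and SETH concern bounded width and do not by themselves refute the statement for unrestricted CNFs; see~\cite{afterETH}.

\paragraph{Constructing the graph.}
We keep the geometry of Tierno and Yang~\cite{ty}, which builds on~\cite{hesse,hp}. Assignments are straight trajectories through a layered grid. An energy coordinate forces any path between two points of a trajectory to keep its direction. Moves are made one coordinate at a time, and part of the assignment is stored in residues of the energy.

What changes is the test that unlocks a shortcut. In~\cite{ty} a shortcut checks a single constraint on three variables. Here a path first walks $S$ layers and executes one instruction of the branching program in each. It may take a long jump only if the program rejects. The path cannot remember the assignment, but it does not need to: its direction is forced, so it reads the same assignment in every layer.

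\subsection{Upper Bound}

We want to bridge \emph{every} chain of length $\beta$, for a small $\beta$. That is enough for both problems.

\begin{observation}\label{obs:bridge}
If a collection of searches bridges every chain of length $\beta$, then the edges $F$ that they contribute form a shortcut set of hopbound $3\beta$. Moreover, if $F$ is any shortcut set of hopbound $h$ and $E\neq\emptyset$, then $\widehat D=\max_{(u,v)\in E\cup F}\dist_G(u,v)$ is an $h$-approximation to $D$.
\end{observation}

\begin{proof}
Suppose a shortest path $u_0,u_1,\dots$ in $G\cup F$ has at least $3\beta$ edges. Then $u_0,u_3,\dots,u_{3\beta}$ is a chain in $G$. A search that bridges it replaces three or more edges of the path by at most two, which is a contradiction. For the second claim, $\widehat D\le D$ because $\widehat D$ is a finite distance. Every reachable pair is joined by at most $h$ edges of $E\cup F$, so $D\le h\widehat D$ by the triangle inequality.
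\end{proof}

\paragraph{Trading guesses for sparsity.}
Our algorithm recurses on convex sets, and a set $H$ costs roughly $T(H)$. Suppose we replace a set $C$ by $1/\lambda$ subsets, in each of which every vertex has at most $\lambda|C|$ ancestors. The total cost is still at most $|C|^2$, and the new instances are closer to trivial. So we can afford to guess a restriction that keeps a piece of the chain and shrinks its ancestor set to a $\lambda$ fraction of $C$, provided that the guess succeeds with probability about $\lambda$.

The sparse subsets are then broken into small \emph{cells}, using the degree peeling of Kogan and Parter~\cite{kp}. They finish by multiplying matrices in each cell. We instead repeat the guessing step inside the cell.

\paragraph{Three kinds of guesses.}
The obvious restriction is to the descendants of a random vertex. It can fail. The ancestors of the chain might form a few thick layers, with all edges present between consecutive layers, so that each ancestor reaches all the later layers. In this example a different restriction works. A late ancestor $b$ is reached by all the early layers, so we can delete the ancestors of $b$. This deletion spares the beginning of the chain, unless a search from $b$ bridges the chain.

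Our main lemma (Lemma~\ref{lem:main}) shows that in every digraph one of three guesses is affordable: the descendants of one vertex, the common descendants of two vertices, or the non-ancestors of one vertex. Call an up-set \emph{heavy} if it contains many ancestors of the chain. If the first two guesses are unaffordable, then two heavy up-sets have a heavy intersection, provided that we move slightly further along the chain. After $O(\log\log n)$ such moves we can intersect $O(\log n)$ up-sets. A moment argument in the style of dependent random choice~\cite{drc} shows that this suffices to produce many vertices $b$ that are reached by almost all early ancestors. These moves are the source of the $\log\log n$ in our bounds.

\section{A Quadratic Lower Bound for Reachability Diameter}\label{sec:lb}

\subsection{Graph construction}

Fix an integer $d\ge2$ and a real $t>0$. Constants in this section may depend on both. We are given a branching program with $N$ variables and $S$ nodes. We may assume that $N$ is large and $S\ge N$.

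\paragraph{Encoding assignments.}
For an integer $\kappa$, put
\[
\lambda=\lceil t\kappa\rceil,\quad q=2^\kappa,\quad L=2^\lambda,\quad w=\lceil2\log N\rceil,\quad k=\Bigl\lfloor\frac{2\kappa+\lambda}{w+1}\Bigr\rfloor.
\]
Choose the least $\kappa$ with $d\kappa+d(\kappa+\lambda)+kw\ge N$. Then
\begin{equation}\label{eq:N}
N=(1-o(1))(d+1)(2+t)\kappa.
\end{equation}
Choose distinct primes $p_1,\dots,p_k$ between $2^w$ and $2^{w+1}$. They exist because $k=O(N)$, and their product is at most $Lq^2$.

For $\mathbf a\in[q]^d$, $\mathbf b\in\mathbb Z^d$ and $e\in\mathbb Z$, define an assignment $X(\mathbf a,\mathbf b,e)$ as follows. List the $\kappa$ bits of each $a_i$, the $\kappa+\lambda$ bits of each $b_i\bmod Lq$, and the lowest $w$ bits of each $e\bmod p_j$. Keep the first $N$ bits. By the Chinese remainder theorem, every assignment is obtained for some $\mathbf a\in[q]^d$, $\mathbf b\in[Lq]^d$ and $e\in[Lq^2]$.

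\paragraph{Positions and moves.}
The set of \emph{positions} $(\tau,\mathbf x,z)$ is
\[
\Pi=\{0,\dots,L\}\times[2Lq]^d\times[(d+1)Lq^2].
\]
A vertex is a position together with a \emph{control state}. One control state is called \emph{base}. A \emph{move} of span $\ell$ in direction $\mathbf a\in[q]^d$ adds $\ell(1,\mathbf a,\|\mathbf a\|^2)$ to the position. It consists of $d$ edges. The $i$-th edge chooses $a_i$, adds $\ell a_i$ to $x_i$, and adds $\ell a_i^2$ to $z$. The last edge also adds $\ell$ to $\tau$. Edges that would leave $\Pi$ are omitted.

A move from $(\tau,\mathbf x,z)$ in direction $\mathbf a$ \emph{sees} the assignment
\[
X(\mathbf a,\ \mathbf x-\tau\mathbf a,\ z-\tau\|\mathbf a\|^2).
\]
Consecutive moves in the same direction see the same assignment.

A move can read any one prescribed variable of the assignment that it sees, using a register with $O(N^2)$ values. If the variable is stored in $a_i$ or $b_i$, the $i$-th edge computes it from $\tau$, $x_i$ and $a_i$. If it is stored in $e\bmod p_j$, the register starts at $z\bmod p_j$, and the $i$-th edge subtracts $\tau a_i^2$ modulo $p_j$.

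\paragraph{Steps and jumps.}
There are two ways to get from one base vertex to the next. In both, each move may choose its direction freely.
\begin{itemize}
\item A \emph{step} is one move of span $1$.
\item A \emph{jump} begins with $S$ moves of span $1$ that simulate the branching program from its start node. Each of them reads the variable queried by the current node and follows the corresponding edge; a sink stays unchanged. If the simulation ends at the $0$-sink, the jump finishes with one move whose span is any of $1,2,4,\dots,L$. Otherwise it cannot be continued.
\end{itemize}
The control state records the type of the move, its span, the number of moves and edges made so far, the current node of the program, and the register. There are $O(S^4)$ control states, and all out-degrees are $O(q\lambda)$. The graph is a DAG. A path with no base vertex in its interior has at most $d(S+1)$ edges.

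\subsection{The diameter gap}

\begin{lemma}\label{lem:gap}
If the program is satisfiable, then $D\ge L$. Otherwise $D=O(S^3)$.
\end{lemma}

\begin{proof}
\emph{When a satisfying assignment exists.} Write it as $X(\mathbf a,\mathbf b,e)$ with $\mathbf b\in[Lq]^d$ and $e\in[Lq^2]$. Let $u$ and $v$ be the base vertices at $(0,\mathbf b,e)$ and $(L,\mathbf b+L\mathbf a,e+L\|\mathbf a\|^2)$. Both positions lie in $\Pi$, and $L$ steps in direction $\mathbf a$ lead from $u$ to $v$.

Consider any path from $u$ to $v$, with moves of spans $\ell_j$ and directions $\mathbf a_j$. Then $\sum_j\ell_j(1,\mathbf a_j,\|\mathbf a_j\|^2)=L(1,\mathbf a,\|\mathbf a\|^2)$. Expanding the square gives $\sum_j\ell_j\|\mathbf a_j-\mathbf a\|^2=0$. So every move has direction $\mathbf a$ and sees the satisfying assignment. No jump can be completed, and the path has $dL$ edges.

\emph{When there is no satisfying assignment.} First suppose that the positions of two base vertices differ by $\ell(1,\mathbf a,\|\mathbf a\|^2)$, for some $\mathbf a\in[q]^d$ and $\ell\ge1$. A simulation that keeps direction $\mathbf a$ reads a single assignment, so it ends at the $0$-sink. While $\ell>S$, jump in direction $\mathbf a$, with the last span equal to the largest power of two not exceeding $\ell-S$. This at least halves $\ell$. Finish with at most $S$ steps. The resulting path has $O(S\lambda)$ edges.

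Now let $u\leadsto v$ be arbitrary base vertices. The difference $\Delta$ of their positions has the form $\sum_{j=1}^\rho\ell_j\mathbf y_j$, with positive integers $\ell_j$ and $\mathbf y_j=(1,\mathbf a_j,\|\mathbf a_j\|^2)$. Choose such a representation with $\rho$ minimal. We claim that $\rho\le\log|\Pi|$, by the argument of Eisenbrand and Shmonin~\cite{es}.

Every subset sum of the $\mathbf y_j$ lies coordinatewise between $0$ and $\Delta$, so these sums take at most $|\Pi|$ values. If $2^\rho>|\Pi|$, then two disjoint index sets $J,J'$, not both empty, have equal sums. By the first coordinate, both are nonempty. Subtract $\min_{j\in J}\ell_j$ from the coefficients in $J$ and add it to those in $J'$. This gives a representation with fewer terms, which proves the claim.

Follow the $\rho$ directions one after another. All coordinates are nondecreasing, so we remain in $\Pi$. Hence $\dist(u,v)=O(S\lambda\log|\Pi|)=O(S^3)$. Finally, on any path, the parts before the first and after the last base vertex have $O(S)$ edges, as does a path with no base vertex.
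\end{proof}

\subsection{Graph size and the choice of parameters}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $\gamma>0$ be a small constant. If $S>2^{\gamma N}$, then exhaustive search already takes time $2^{(1-\gamma)N}S^{O(1)}$. So assume $S\le2^{\gamma N}$. We have $|\Pi|=\Theta((Lq)^{d+2})$, $n\ge q^{d+2}$ and $m=O(nq\lambda)$. Therefore
\begin{align*}
\log n&\le\bigl((d+2)(1+t)+O(\gamma)+o(1)\bigr)\kappa,\\
\log(m+n)&\le\bigl((d+2)(1+t)+1+O(\gamma)+o(1)\bigr)\kappa.
\end{align*}
The graph can be built in time $(m+n)S^{O(1)}$. The two cases of Lemma~\ref{lem:gap} differ by a factor of at least $2^{(t-O(\gamma)-o(1))\kappa}$. So, for small enough $\gamma$, an $n^\delta$-approximation decides satisfiability whenever
\begin{equation}\label{eq:delta}
\delta<\frac{t}{(d+2)(1+t)}.
\end{equation}

For (i), take $d$ large and $t$ small, so that $1/(d+2)<\eps$ and
\[
(2-\eps)(d+2)(1+t)<(d+1)(2+t).
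\]
Take any $\delta>0$ satisfying~\eqref{eq:delta}. Then $m\le n^{1+\eps}\le n^{2-\eps}$. By~\eqref{eq:N}, for small $\gamma$ we have $n^{2-\eps}\le2^{(1-\eta)N}$ with a constant $\eta>0$. An algorithm as in (i) would thus contradict Hypothesis~\ref{hyp:bp}.

For (ii), take $d=3$ and $t<2$ with $t/(5(1+t))>2/15-\eps$. Then~\eqref{eq:delta} holds for $\delta=2/15-\eps$. Also $\log(m+n)\le(6+5t+O(\gamma)+o(1))\kappa$, while $N=(8+4t-o(1))\kappa$. Since $6+5t<8+4t$, we get the same contradiction.
\end{proof}

\section{Upper Bound}\label{sec:ub}

Fix $r$ with $4\le r\le\log\log n$, and let $n$ be large. Put
\[
Q=\lceil n^{1/r^2}\rceil,\qquad M=Q^r,\qquad \Lambda=\{Q^k/M^2:\ k=0,1,\dots,r\}.
\]
Then $n^{1/r}\le M\le n^{2/r}$. Also $Q\ge2^{\log n/(\log\log n)^2}$, so $Q$ exceeds every fixed power of $\log n$. We use this to absorb logarithmic factors. The letter $c$ denotes a sufficiently large constant.

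\subsection{Algorithm}

We need to discard vertices with many ancestors while keeping the remaining set convex. A threshold version of Cohen's size estimator~\cite{cohen} does this.

\begin{lemma}\label{lem:prune}
Given a convex set $H$ and a real $x\ge1$, a procedure $\Prune^-(H,x)$ returns a down-set of $H$ in time $O(T(H)\log n)$. With high probability, the down-set contains every vertex with at most $x$ ancestors in $H$, and no vertex with more than $4x$. A symmetric procedure $\Prune^+(H,x)$ counts descendants and returns an up-set.
\end{lemma}

\begin{proof}
Run $\Theta(\log n)$ independent rounds. In each, sample every vertex of $H$ with probability $1/(4x)$, and mark all descendants of the sample by one BFS. Return the vertices marked in at most half of the rounds. If $u\leadsto v$, then $v$ is marked whenever $u$ is, so the output is always a down-set. In one round, a vertex with at most $x$ ancestors is marked with probability at most $1/4$. A vertex with more than $4x$ ancestors is marked with probability at least $1-1/e$. Chernoff and union bounds finish the proof.
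\end{proof}

Algorithm~\ref{alg:main} describes one \emph{trial}, which is the call $\Recurse(V,n)$. In every call, $x$ is an upper bound on the number of ancestors of a vertex in $H$. All sets that occur are convex, whatever the random choices, so all computed distances are exact.

\begin{algorithm}[!ht]
\caption{One trial of the shortcut construction.}\label{alg:main}
\textbf{Procedure} $\Recurse(H,x)$. For each cell $C$ output by $\Localize(H,x)$:
\begin{enumerate}\setlength{\itemsep}{1pt}
\item If $|C|\le M^2$, search from every vertex of $C$ in $C$.
\item Otherwise, call $\Recurse(H',x/\sqrt M)$ for each set $H'$ output by $\Split(C)$.
\end{enumerate}
\textbf{Procedure} $\Localize(H,x)$. Let $z_i=n/Q^i$, and let $I$ be the least integer with $z_I<1$.
\begin{enumerate}\setlength{\itemsep}{1pt}
\item Put $H_0=H$, and $H_i=\Prune^-(H_{i-1},z_i)\cap\Prune^+(H_{i-1},z_i)$ for $1\le i<I$.
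\item For $0\le i<I$, sample each $s\in H_i$ independently with probability $\min\{1,c\log n/z_{i+1}\}$, and search from each sampled $s$ in $H_i$.
\item Output as \emph{cells} those of the resulting sets $R^+_{H_i}(s)$ and $R^-_{H_i}(s)$ that have at most $4Qx$ vertices.
\end{enumerate}
\textbf{Procedure} $\Split(C)$. Samples are uniform in $C$ and independent. Search from every sampled vertex in $C$.
\begin{enumerate}\setlength{\itemsep}{1pt}
\item Output $\Prune^-(C,|C|/M)$.
\item For each $\lambda\in\Lambda$, sample $\lceil cQ\log n/\lambda\rceil$ vertices $a$.\\ For each, output $\Prune^-(R_C^+(a),\lambda|C|)$.
\item Sample $\lceil cM^2\log n\rceil$ pairs $(a,a')$.\\ For each, output $\Prune^-(R_C^+(a)\cap R_C^+(a'),|C|/M^2)$.
\item Sample $\lceil cM\log n\rceil$ vertices $b$.\\ For each, output $\Prune^-(C\setminus R_C^-(b),|C|/M)$.
\end{enumerate}
\end{algorithm}

Until the proof of Theorem~\ref{thm:shortcut} we analyze an \emph{idealized} trial. In it, any output of $\Prune^\pm$ that violates the guarantee of Lemma~\ref{lem:prune} is replaced, at no cost, by the exact set of vertices with at most $x$ ancestors or descendants.

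\paragraph{Running time.}
Every threshold used in $\Split(C)$ lies between $1$ and $|C|/M$. So in each output $H'$, every vertex has at most
\[
4|C|/M\le16Qx/M\le x/\sqrt M
\]
ancestors, where we used $r\ge4$. This maintains the meaning of $x$. At recursion level $2r$ we have $x=n/M^r\le1$, so all cells have at most $4Q\le M^2$ vertices. The levels are therefore $0,\dots,2r$.

\begin{lemma}\label{lem:time}
An idealized trial takes expected time $O(M^{12}T)$.
\end{lemma}

\begin{proof}
Consider $\Localize(H,x)$, and note that $I\le r^2+1$. Every vertex has at most $4z_i$ ancestors and at most $4z_i$ descendants in $H_i$. Conditioned on $H_i$,
\[
\mathbb E\sum_{s\text{ sampled in }H_i}\bigl(|R^+_{H_i}(s)|^2+|R^-_{H_i}(s)|^2\bigr)
\le\frac{c\log n}{z_{i+1}}\cdot4z_i\cdot2T(H_i)\le8cQ\log n\cdot T(H).
\]
A forward BFS from $s$ scans only edges inside $R^+_{H_i}(s)$, and likewise backward. So the sum on the left also bounds the cost of the searches and of building the cells. Summing over $i$, the procedure takes expected time $O(Q^2T(H))$, and its cells satisfy $\mathbb E\sum_C|C|^2\le Q^2T(H)$.

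Now consider a cell $C$. If $|C|\le M^2$, its searches cost $O(M^2|C|^2)$. Otherwise $\Split(C)$ has $O(rQM^2\log n)$ outputs, each computed in time $O(|C|^2\log n)$, for a total of $O(M^3|C|^2)$. An output $H'$ pruned at threshold $\lambda|C|$ has $T(H')\le4\lambda|C|^2$. Each step of $\Split$, and each value of $\lambda$ in Step~2, produces $O(Q\log n/\lambda)$ outputs at its threshold $\lambda|C|$. Hence
\[
\sum_{H'}T(H')=O(rQ\log n)\,|C|^2\le Q^2|C|^2.
\]
The expected sum of $T(H)$ over the calls at level $\ell$ is thus at most $Q^{4\ell}T\le M^8T$. A call costs $O(M^3Q^2T(H))$ in expectation, excluding its children. There are $2r+1$ levels and $rQ^2\le M$, which gives the bound.
\end{proof}

\subsection{Correctness}

We follow a fixed chain through the recursion. Each procedure either bridges the chain or keeps a definite fraction of it inside one output. We begin with $\Localize$. Put $K_1=2r^2+2$, so that $K_1\ge2I$.

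\begin{lemma}\label{lem:localize}
Let $w_0,\dots,w_{K_1}$ be a chain in $H$. With high probability, some cell output by $\Localize(H,x)$ contains $w_j$ and $w_{j+1}$ for some $j$.
\end{lemma}

\begin{proof}
Condition on the sets $H_i$. Let $i<I$ be the largest index with $w_i,\dots,w_{K_1-i}\in H_i$, and write $j=K_1-i-1$. Note that $j\ge i+1$.

We claim that, in $H_i$, either $w_j$ has more than $z_{i+1}$ ancestors or $w_{i+1}$ has more than $z_{i+1}$ descendants. For $i=I-1$ this holds because $z_I<1$. For smaller $i$, if both fail, then each of $w_{i+1},\dots,w_j$ has at most $z_{i+1}$ ancestors and at most $z_{i+1}$ descendants in $H_i$. They then all lie in $H_{i+1}$, contrary to the choice of $i$.

In the first case, some ancestor $s$ of $w_j$ is sampled with high probability. The set $R^+_{H_i}(s)$ contains $w_j$ and $w_{j+1}$. Since $w_j$ has at most $x$ ancestors, $z_{i+1}<x$. So the set has at most $4z_i\le4Qx$ vertices and is output.

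In the second case, some descendant $s$ of $w_{i+1}$ is sampled with high probability. The set $R^-_{H_i}(s)$ contains $w_i$ and $w_{i+1}$, and has at most $x$ vertices.
\end{proof}

The next lemma is the core of the paper. It is a deterministic statement about reachability, and its four cases correspond to the four steps of $\Split$. Put
\[
g=r+1,\qquad t=\lceil\log n\rceil+1,\qquad h=(g+1)\lceil\log t\rceil,\qquad K_2=1+2g+2h.
\]
Thus $K_2=O(r\log\log n)$.

\begin{lemma}\label{lem:main}
Let $C$ be convex and let $w_0,\dots,w_{K_2}$ be a chain in $C$. Write $R^\pm=R_C^\pm$ and $A_j=R^-(w_j)$. Let $\mu$ denote the uniform probability measure on $C$, and also on $C\times C$. At least one of the following holds.
\begin{enumerate}
\item[(1)] $\mu(A_1)\le1/M$.
\item[(2)] For some $j<K_2$ and $\lambda\in\Lambda$,
\[
\mu\{a\in A_j:\ \mu(R^+(a)\cap A_{j+1})\le\lambda\}\ge\lambda/Q.
\]
\item[(3)] For some $j<K_2$,
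\[
\mu\{(a,a')\in A_j\times A_j:\ \mu(R^+(a)\cap R^+(a')\cap A_{j+1})\le1/M^2\}\ge1/M^2.
\]
\item[(4)] $\mu\{b\in A_{K_2}:\ \mu(A_1\setminus R^-(b))\le1/M\}\ge1/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (1), (2) and (3) fail. We prove (4). Call an up-set $U$ of $C$ \emph{heavy at time $j$} if $\mu(U\cap A_j)\ge1/M$. Since $A_0\subseteq A_1\subseteq\cdots$, it is then heavy at all later times. All times used below are at most $K_2$.

\medskip\noindent
\emph{Step 1: every $X\subseteq A_j$ with $\mu(X)\ge1/M^2$ contains a vertex $a$ such that $R^+(a)$ is heavy at time $j+g$.}

Let $\lambda_k=Q^k/M^2$. Since (2) fails, for $0\le k\le r$, every subset of $A_{j+k}$ of measure at least $\lambda_k/Q$ contains a vertex $a_k$ with
\[
\mu(R^+(a_k)\cap A_{j+k+1})>\lambda_k.
\]
Apply this first to $X$, with $k=0$. For $k=1,\dots,r$, apply it to $R^+(a_{k-1})\cap A_{j+k}$, whose measure exceeds $\lambda_{k-1}=\lambda_k/Q$. We obtain $a_0\leadsto a_1\leadsto\dots\leadsto a_r$ with $a_0\in X$. Since $R^+(a_r)\subseteq R^+(a_0)$ and $\lambda_r=1/M$, the vertex $a=a_0$ is as required.

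\medskip\noindent
\emph{Step 2: the intersection of at most $t$ up-sets that are heavy at time $j$ is heavy at time $j+h$.}

Let $U$ and $U'$ be heavy at time $j$. The product $(U\cap A_j)\times(U'\cap A_j)$ has measure at least $1/M^2$. Since (3) fails, it contains a pair $(a,a')$ for which
\[
X=R^+(a)\cap R^+(a')\cap A_{j+1}
\]
has measure greater than $1/M^2$. By Step~1, $X$ contains a vertex $a''$ with $R^+(a'')$ heavy at time $j+1+g$. As $U$ and $U'$ are up-sets, $R^+(a'')\subseteq U\cap U'$. So $U\cap U'$ is heavy at time $j+g+1$. For up to $t$ sets, intersect them in pairs along a binary tree of depth at most $\lceil\log t\rceil$.

\medskip
Now let $Z$ be the set of $a\in A_1$ for which $R^+(a)$ is heavy at time $1+g$. By Step~1,
\begin{equation}\label{eq:Z}
\mu(A_1\setminus Z)<1/M^2.
\end{equation}
Since (1) fails, $Z$ is nonempty. Put $j^*=1+g+h$.

\medskip\noindent
\emph{Step 3: for every nonempty $Y\subseteq Z$ there is a vertex $b$ such that at least half of $Y$ reaches $b$, and $R^+(b)$ is heavy at time $j^*+g$.}

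For $b\in C$, let $f(b)$ be the fraction of $Y$ that reaches $b$. Choose $a_1,\dots,a_t$ independently and uniformly from $Y$. By Step~2, $\bigcap_lR^+(a_l)$ is heavy at time $j^*$ for every outcome. A fixed $b$ lies in this intersection with probability $f(b)^t$. Taking expectations,
\[
\frac1{|C|}\sum_{b\in A_{j^*}}f(b)^t\ge\frac1M.
\]
The vertices with $f(b)<1/2$ contribute at most $2^{-t}\le1/(2n)\le1/(2M)$ to the left side. Hence the set $\{b\in A_{j^*}:f(b)\ge1/2\}$ has measure at least $1/(2M)\ge1/M^2$. Step~1, applied to this set, gives $b$.

\medskip\noindent
\emph{Step 4: conclusion.}

Start with $Y=Z$. Apply Step~3, remove from $Y$ the vertices that reach $b$, and repeat until $Y$ is empty. Since $|Z|\le n<2^t$, this yields at most $t$ vertices $b_1,b_2,\dots$, and every vertex of $Z$ reaches one of them. By Step~2, the up-set $U=\bigcap_lR^+(b_l)$ is heavy at time $j^*+g+h=K_2$. That is, $\mu(U\cap A_{K_2})\ge1/M$. Every $b\in U$ is reached by all the $b_l$, and so by all of $Z$. By~\eqref{eq:Z}, it satisfies $\mu(A_1\setminus R^-(b))<1/M^2$. This proves (4).
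\end{proof}

\begin{lemma}\label{lem:split}
Let $w_0,\dots,w_{K_2}$ be a chain in a cell $C$ with $|C|>M^2$. With high probability, either a search made by $\Split(C)$ bridges the chain, or some output contains $w_j$ and $w_{j+1}$ for some $j$.
\end{lemma}

\begin{proof}
Suppose an up-set $U$ of $C$ contains $w_j$, and $|U\cap A_{j+1}|\le y$. Then $U$ contains $w_{j+1}$ too, and both vertices have at most $y$ ancestors in $U$. So both lie in $\Prune^-(U,y)$. We apply this remark in each case of Lemma~\ref{lem:main}.

In case (1), take $U=C$ and $j=0$; this is Step~1 of $\Split$. In case (2), Step~2 samples a vertex $a$ from the set described there with high probability, and we take $U=R^+(a)$. In case (3), Step~3 samples a pair from the set described there with high probability, and we take $U=R^+(a)\cap R^+(a')$.

In case (4), with high probability Step~4 samples some $b\in A_{K_2}$ with $|A_1\setminus R^-(b)|\le|C|/M$. If $w_0\leadsto b$, then $w_0\leadsto b\leadsto w_{K_2}$, and the search from $b$ bridges the chain. Otherwise $w_0$ lies in the up-set $U=C\setminus R^-(b)$, and the remark applies with $j=0$.
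\end{proof}

Put $\beta=(K_1K_2)^{2r+1}$. Since $r\le\log\log n$, we have $\beta=(\log\log n)^{O(r)}$, and in particular $\beta\le Q$.

\begin{lemma}\label{lem:trial}
An idealized trial bridges any fixed chain of length $\beta$ with high probability.
\end{lemma}

\begin{proof}
We maintain that, unless the chain is already bridged, some call $\Recurse(H,x)$ at level $\ell$ has a contiguous subchain of length $(K_1K_2)^{2r+1-\ell}$ inside $H$. This holds at level $0$.

Given such a call, apply Lemma~\ref{lem:localize} to $K_1+1$ equally spaced terms of the subchain. Some cell $C$ contains two consecutive ones. By convexity it contains all the terms between them, which form a subchain of length $K_2(K_1K_2)^{2r-\ell}$.

If $|C|\le M^2$, the search from the first of these terms bridges the chain. This case always occurs at level $2r$. Otherwise, apply Lemma~\ref{lem:split} to $K_2+1$ equally spaced terms. Either the chain is bridged or, again by convexity, some output contains a subchain of length $(K_1K_2)^{2r-\ell}$.

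Each of these $O(r)$ applications uses fresh randomness, on a subchain determined by the earlier choices. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcut}]
First estimate $T$. Run $\Prune^-(V,2^i)$ for $0\le i\le\lceil\log n\rceil$, and let $i(v)$ be the least $i$ for which $v$ is kept. With high probability, $\widehat T=\sum_v4\cdot2^{i(v)}$ lies between $T$ and $8T$. Assume that it does.

Run independent trials, and stop each one after $c\,M^{12}\widehat T$ operations. By Lemma~\ref{lem:time} and Markov's inequality, an idealized trial finishes within this budget with probability at least $3/4$. Only polynomially many calls to $\Prune^\pm$ fit in the budget, so the real and idealized trials agree with high probability. By Lemma~\ref{lem:trial}, a real trial therefore bridges a fixed chain of length $\beta$ with probability at least $1/2$.

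There are at most $n^{\beta+1}$ such chains. After $O(\beta\log n)\le M$ trials, all of them are bridged with high probability. By Observation~\ref{obs:bridge}, the edges contributed by the searches form a shortcut set of hopbound $3\beta$. The total time is $O(M^{13}T)=O(n^{26/r}T)$, which is $T^{1+O(1/r)}$ because $n\le T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
If $E=\emptyset$, return $0$. Otherwise combine Theorem~\ref{thm:shortcut} with the second part of Observation~\ref{obs:bridge}. For the first bound take $r=\lceil26/\eps\rceil$. For the second take $r=\lfloor\sqrt{\log\log n}\rfloor$.
\end{proof}

\subsection{Sparser graphs}

For Corollary~\ref{cor:density} we use the recursive partition of~\cite{jls}, with the analysis of Ashvinkumar et al.~\cite[Proposition~4.1, Lemma~4.5 and Observation~4.6]{abgs}. The form below, for general digraphs, follows from Lemmas~1 and~2 of~\cite{ty} by Markov's inequality, as in their Lemma~6.

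\begin{lemma}[\cite{jls,abgs,ty}]\label{lem:jls}
There is a randomized $\Ot(m+n)$-time procedure that lists convex sets $H_1,H_2,\dots$, with $\Ot(n)$ vertices and $\Ot(m)$ induced edges in total, and performs searches in them. For every fixed shortest path $P$ and every $1\le x\le n$, the following holds with probability at least $1/2$. The path $P$ can be cut into at most $n^{o(1)}\sqrt{n/x}$ vertex-disjoint subpaths, each of which lies in some $H_i$ and has one of two properties:
\begin{itemize}
\item a vertex $s$ searched in $H_i$ is reached by the first vertex of the subpath and reaches its last vertex; or
\item every vertex of the subpath has at most $x$ ancestors in $H_i$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Let $x=\lceil m/n\rceil$ and run this procedure. Form the disjoint union of the graphs induced by the sets $\Prune^-(H_i,x)$, and add $n$ isolated vertices. This takes time $\Ot(m)$, since $\Prune^-$ makes only $O(\log n)$ BFS calls. With high probability the union has $\Ot(nx)=\Ot(m)$ reachable pairs. Theorem~\ref{thm:shortcut} gives it a shortcut set of hopbound $n^{o(1)}$ in time $m^{1+o(1)}$. By convexity, these edges are shortcuts of $G$ with exact lengths.

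A subpath of the first kind in Lemma~\ref{lem:jls} can be crossed in two hops, using the search from $s$. A subpath of the second kind survives the pruning, so it can be crossed in $n^{o(1)}$ hops. Thus, with constant probability, the endpoints of $P$ are joined by
\[
n^{o(1)}\sqrt{n/x}\le n^{1+o(1)}/\sqrt m
\]
hops. Fix one shortest path for each reachable pair, repeat $O(\log n)$ times, and take the union of the shortcut sets. Observation~\ref{obs:bridge} then gives the estimate of $D$.
\end{proof}

\end{document}
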